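\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hb}{\underline{\mathcal{H}}}
\newcommand{\CH}{\mathcal{CH}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Db}{\underline{D}}
\newcommand{\Pb}{\underline{P}}
\newcommand{\us}{\underline{s}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\omb}{\underline{\omega}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\bb}{\underline{\beta}}
\newcommand{\no}{\mathring{\nabla}}
\newcommand{\pr}{\partial}
\newcommand{\mm}{\mathfrak{m}}
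\newcommand{\M}{\mathbf{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\SSS}{\mathbb{S}^2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\textbf{Nonlinear stability of the Cauchy horizon\\ of extremal Kerr spacetime}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Einstein vacuum equations, without symmetry, inside a black hole whose event horizon settles down to that of extremal Kerr. If the convergence holds at any inverse polynomial rate, we show that a Cauchy horizon issues from timelike infinity and that the metric extends continuously across it. If the rate is faster than $v^{-1/2}$, the extension has locally square integrable Christoffel symbols. This gives the extremal counterpart of the $C^0$-stability theorem of Dafermos--Luk \cite{DL}, and it allows for the curvature growth along the event horizon due to the Aretakis instability. The proof is carried out in physical space. It rests on the fact that, in logarithmic time, the degenerate horizon behaves like a non-degenerate one.
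\end{abstract}

\section{Introduction}

The dynamics of the Einstein vacuum equations
\begin{equation}\label{eq:vacuum}
\operatorname{Ric}(g)=0
\end{equation}
near a sub-extremal Kerr solution, $|a|<M$, is by now well understood, both outside and inside the black hole. In the extremal case $|a|=M$, most rigorous results concern the linear wave equation. Axisymmetric waves decay \cite{Ar12}, by estimates which Giorgi--Wan \cite{GW} derived in physical space, and yet their transversal derivatives grow along the event horizon \cite{Ar15}. Outside of axisymmetry the decay is slower and the growth is stronger \cite{Ga3}. The question behind these works is what such effects do to the spacetime itself. In particular, one may fear that they replace the Cauchy horizon of extremal Kerr with a singularity that no observer can cross (see \cite{Marolf}).

In this paper we show, for the full equations \eqref{eq:vacuum}, that this does not happen near timelike infinity.

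By scaling we take $M=a=1$. We consider smooth characteristic data for \eqref{eq:vacuum} on two null hypersurfaces meeting in a sphere,
\[
\HH=\{u=0,\ 1\le v<\infty\}\times\SSS,\qquad \Hb=\{v=1,\ 0\le u\le u_1\}\times\SSS .
\]
The first plays the role of the event horizon and the second enters the black hole. Here $v$ and $u$ are affine parameters, and the coordinates $x\in\SSS$ are constant along the generators. Each section of $\HH$ carries a metric $\gamma$ and a rotation one-form $\varpi$, where $\varpi(Y)$ is the $\pr_v$-component of $\nabla_Y\pr_v$. On the horizon of extremal Kerr these are
\begin{equation}\label{eq:horizon}
\gamma_0=\Gamma\,d\theta^2+\frac{4\sin^2\theta}{\Gamma}\,d\varphi^2,\qquad
\varpi_0=\frac{d\Gamma-Z^\flat}{2\Gamma},\qquad \text{where }\ \Gamma=1+\cos^2\theta,\quad Z=\pr_\varphi .
\end{equation}
Let $\no$ be the connection of $\gamma_0$. We say that the data \emph{settle down to extremal Kerr at rate $p_0>0$} if, for all $j,k\ge0$,
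\begin{equation}\label{eq:hyp}
\big|(v\pr_v)^j\no^k(\gamma-\gamma_0)\big|+\big|(v\pr_v)^j\no^k(\varpi-\varpi_0)\big|\le C_{jk}\,v^{-p_0}\qquad\text{on }\HH .
\end{equation}
We scale $u$ so that $g(\pr_u,\pr_v)=-2\Gamma$ on $\HH\cap\Hb$. We write the solution in double null gauge,
\begin{equation}\label{eq:gauge}
g=-4N\,du\,dv+\gamma_{AB}(dx^A-B^Adu)(dx^B-B^Bdu),
\end{equation}
with $N=\Gamma$ on $\HH\cup\Hb$ and $B=0$ on $\Hb$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let smooth characteristic data settle down to extremal Kerr at some rate $p_0>0$, and let $0<q<\min(p_0,1)$. Then there is $u_0>0$ with the following properties.
\begin{enumerate}
\item The vacuum solution exists and is smooth, in the gauge \eqref{eq:gauge}, on all of $\{0\le u\le u_0,\ 1\le v<\infty\}$.
\item In the coordinates $(u,V,x)$, with $V=-1/v$, the metric extends as a Lorentzian metric of class $C^{0,q}_{\rm loc}$ to the null hypersurface
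\[
\CH=\{V=0,\ 0<u\le u_0\}.
\]
Its Christoffel symbols are $O(|V|^{q-1})$ as $V\to0$, locally uniformly in $u>0$.
\item For $uv\ge1$, up to and including $\CH$, we have $|\gamma-\gamma_0|\le Cu^{q}$. In particular the sections of $\CH$ converge to the extremal Kerr horizon sphere as $u\to0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The solution of Theorem \ref{thm:main} extends across $\CH$ as a Lorentzian manifold with continuous metric. If $p_0>\frac12$, it has such an extension with Christoffel symbols in $L^2_{\rm loc}$.
\end{corollary}

The theorem assumes no symmetry and no smallness. It also assumes nothing about the data on $\Hb$ beyond smoothness. Data satisfying \eqref{eq:hyp} can be prescribed freely, and they include examples whose curvature grows without bound along $\HH$; see Appendix \ref{sec:data}. For generic perturbations the mode analysis of \cite{CGZ,GZ,HR} predicts $p_0=\frac12$, with oscillations in $\log v$ and with a curvature component growing like $v^{3/2}$. This behaviour is allowed by \eqref{eq:hyp}. In axisymmetry one expects $p_0\ge1$, by analogy with \cite{AAG}. In that case Corollary \ref{cor:main} gives extendibility even in the class used in Christodoulou's formulation of strong cosmic censorship \cite{Chr}.

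As in \cite{DL}, the behaviour along the event horizon is a hypothesis. Deriving \eqref{eq:hyp} from Cauchy data is the exterior stability problem for extremal Kerr, which we do not address. Nor do we prove that $\CH$ is singular when $p_0\le\frac12$.

\subsection{Previous works}

We recall first what is known in the exterior. Aretakis proved decay for axisymmetric waves on extremal Kerr \cite{Ar12} and found the horizon instability \cite{Ar15}. Lucietti--Reall \cite{LR} extended the instability mechanism to gravitational perturbations. Mode stability is due to Teixeira da Costa \cite{TdC}. For bounded azimuthal number, and under a qualitative integrability assumption, Gajic \cite{Ga3} derived the $v^{-1/2}$ tail of scalar waves on the horizon. Fang--Giorgi--Wan \cite{FGW} proved decay without symmetry on slowly rotating extremal Kerr--Newman.

For the nonlinear equations, Angelopoulos--Kehle--Unger \cite{AKU1,AKU2} treated extremal Reissner--Nordstr\"om in spherical symmetry. For the stability of Kerr in the full sub-extremal range see Hintz \cite{Hintz} and Szeftel \cite{Szeftel}. Extremal horizons can form dynamically, as shown by Kehle--Unger \cite{KU} with charged matter and by Czimek \cite{Czimek} in vacuum.

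In the interior, Dafermos \cite{Da} proved the $C^0$-stability of the sub-extremal Reissner--Nordstr\"om Cauchy horizon in spherical symmetry. Dafermos--Luk \cite{DL}, building on \cite{Luk18}, proved it in vacuum without symmetry for Kerr with $0<|a|<M$. There the blueshift is exponential, and polynomial tails make the Cauchy horizon singular; see for instance \cite{Gu}.

The extremal case was studied numerically in \cite{MRT}. Gajic \cite{Ga1,Ga2} proved that linear waves which decay suitably along the event horizon extend across the Cauchy horizon with finite energy. His results cover extremal Reissner--Nordstr\"om and axisymmetric waves on extremal Kerr. The closest result to ours is that of Gajic--Luk \cite{GL}, who proved a nonlinear version for a charged scalar field in spherical symmetry. To our knowledge, there has been no nonlinear stability result for an extremal Cauchy horizon in vacuum, or outside of spherical symmetry.

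\subsection{Overview of the result}

Near timelike infinity, the whole interior of extremal Kerr is modelled on the near-horizon geometry $g_0$ of Bardeen--Horowitz \cite{BH}. We therefore perturb $g_0$, and we regard Kerr itself as one of the perturbations. The metric $g_0$ has the Killing vectorfield $S=v\pr_v-u\pr_u$, with respect to which $\HH$ has surface gravity one. (This is the near-NHEK description of \cite{BHSS}. Its link with the horizon instability is stressed in \cite{GZ,HR}.) The corresponding Killing time is $s=\log v$, and in this time \eqref{eq:hyp} is \emph{exponential} decay along a \emph{non-degenerate} horizon.

We use $t=\log(uv)$ as a time function, so that $\HH$ lies at $t=-\infty$ and $\CH$ at $t=+\infty$. After a rescaling, the Einstein equations become a symmetric hyperbolic system with coefficients bounded uniformly in $t$. Its energy estimates lose a factor $e^{Ct}$, which we overcome in two different ways.

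In the redshift region $t\le0$ we subtract a Taylor polynomial of the solution at $\HH$. The horizon instability makes $\pr_u^j\gamma$ as large as $v^{j-p_0}$, but the corresponding Taylor term is only $(uv)^jv^{-p_0}$. The remainder vanishes at $t=-\infty$ so fast that the loss does not matter. This is a form of the redshift effect of \cite{DR}.

In the blueshift region $t\ge0$ we accept the loss for the highest derivatives, and we check that its exponent does not depend on their number. The low derivatives satisfy transport equations in which every term that loses a derivative has a decaying coefficient. Interpolation then closes the estimates. We borrow this scheme from the work of Rodnianski--Speck \cite{RS} and Fournodavlos--Rodnianski--Speck \cite{FRS} on big bang singularities. It replaces the renormalized curvature estimates of \cite{Luk18,DL}.

Section \ref{sec:kerr} describes extremal Kerr and its near-horizon geometry. Section \ref{sec:prelim} collects the equations and the basic energy inequality. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:estimates}, and Appendix \ref{sec:data} constructs admissible data.

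\section{Extremal Kerr spacetime}\label{sec:kerr}

In Section \ref{sec:metric} we compute the horizon data \eqref{eq:horizon}. In Sections \ref{sec:nhek} and \ref{sec:log} we introduce the background metric and the coordinates used in the proof.

\subsection{The metric and the event horizon}\label{sec:metric}

In ingoing coordinates $(w,r,\theta,\varphi^*)$, with $\Delta=(r-1)^2$ and $\varrho^2=r^2+\cos^2\theta$, the extremal Kerr metric is
\begin{align*}
g_{\rm Kerr}={}&-\frac{\Delta-\sin^2\theta}{\varrho^2}\,dw^2+2\,dw\,dr-\frac{4r\sin^2\theta}{\varrho^2}\,dw\,d\varphi^*-2\sin^2\theta\,dr\,d\varphi^*\\
&+\varrho^2d\theta^2+\frac{\sin^2\theta}{\varrho^2}\big((r^2+1)^2-\Delta\sin^2\theta\big)(d\varphi^*)^2 .
\end{align*}
The event horizon $\{r=1\}$ is generated by the Killing vectorfield $\widehat T=\pr_w+\frac12\pr_{\varphi^*}$. Its surface gravity vanishes, so $w$ is an affine parameter, and $\varphi=\varphi^*-\frac12w$ is constant along the generators. The metric of the sections is $\gamma_0$. On the horizon, for $Y$ tangent to a section,
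\[
d\widehat T^\flat(Y,\pr_r)=2\varpi(Y)\,g(\widehat T,\pr_r),\qquad g(\widehat T,\pr_r)=\frac\Gamma2,\qquad \pr_r\,g(\widehat T,\pr_{\varphi^*})=\frac{2\sin^2\theta}{\Gamma}.
\]
This gives $\varpi=\varpi_0$.

\subsection{The near-horizon geometry}\label{sec:nhek}

In Kruskal coordinates on its $\mathrm{AdS}_2$ factor, the near-horizon metric of \cite{BH} is
\begin{equation}\label{eq:nhek}
g_0=-\frac{4\Gamma\,du\,dv}{(1+uv)^2}+\Gamma\,d\theta^2+\frac{4\sin^2\theta}{\Gamma}\Big(d\varphi+\frac{2v\,du}{1+uv}\Big)^2 .
\end{equation}
It solves \eqref{eq:vacuum} and has the form \eqref{eq:gauge}. On $\{u=0\}$ it induces $N=\Gamma$ and the data \eqref{eq:horizon}. It is invariant under the flows of $Z$ and of $S=v\pr_v-u\pr_u$. A subscript $0$ on a geometric quantity will indicate its value for $g_0$.

\subsection{Logarithmic coordinates}\label{sec:log}

For $u>0$ we set
\[
s=\log v,\qquad \us=\log u,\qquad t=s+\us,\qquad y=uv=e^t,\qquad z=e^{t/2}.
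\]
Then \eqref{eq:gauge} becomes
\begin{equation}\label{eq:loggauge}
g=-4\Omega^2ds\,d\us+\gamma_{AB}(dx^A-b^Ad\us)(dx^B-b^Bd\us),\qquad \Omega^2=uvN,\qquad b=uB .
\end{equation}
The null generators are $L=\pr_s$ and $\Lb=\pr_{\us}+b$. The vectorfield $S=\pr_s-\pr_{\us}$ is tangent to the level sets of $t$, which are spacelike. For $g_0$ we have
\begin{equation}\label{eq:background}
\Omega_0^2=\frac{\Gamma y}{(1+y)^2},\qquad b_0=-\frac{2y}{1+y}\,Z .
\end{equation}
In particular $\Omega_0^2\sim e^{-|t|}$. We write $h=\log(\Omega/\Omega_0)$.

\section{Preliminaries}\label{sec:prelim}

In Section \ref{sec:equations} we recall the equations in double null gauge, and in Section \ref{sec:system} we write them as a symmetric hyperbolic system. Section \ref{sec:energy} contains the energy inequality and Section \ref{sec:local} the continuation criterion.

\subsection{The Einstein equations in double null gauge}\label{sec:equations}

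Let $D=\pr_s$ and $\Db=\pr_{\us}+\LL_b$ be the Lie derivatives along $L$ and $\Lb$ of tensors on the spheres. From now on $\nabla$ and $K$ denote the connection and the Gauss curvature of $\gamma$. We put $e_4=L/\Omega$ and $e_3=\Lb/\Omega$, and we define
\[
\chi=\tfrac12D\gamma,\qquad \chib=\tfrac12\Db\gamma,\qquad \omega=D\log\Omega,\qquad \omb=\Db\log\Omega .
\]
The torsions $\eta,\etab$ and the curvature components $\alpha,\beta,\rho,\sigma,\bb,\ab$ are those of the null pair $(e_3,e_4)$, as in \cite[Chapter 1]{Chr} and \cite[Section 2.2]{Luk12}. Our $\chi$ and $\chib$ are $\Omega$ times those of these references. On $\HH$ we have $\etab=\varpi$. For $g_0$,
\[
\chi_0=\chib_0=0,\qquad \omega_0=\omb_0=\frac{1-y}{2(1+y)},\qquad \eta_0=\frac{d\Gamma+Z^\flat}{2\Gamma},\qquad \etab_0=\varpi_0 .
\]

We write $T*T'$ for a sum of contractions of $T\otimes T'$, taken with $\gamma$ and its area form and having constant coefficients. We eliminate the curvature from the null structure equations by means of the Gauss and Codazzi equations. This gives
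\begin{gather}
Db=-2\Omega^2(\eta-\etab)^\sharp,\qquad \eta+\etab=2\,d\log\Omega,\label{eq:b}\\
D\eta=\dv\chi-d\tr\chi+(\tr\chi)\,\etab,\label{eq:eta}\\
\Db\chi=\Omega^2\big(\nabla\eta+(\nabla\eta)^T+2\eta\otimes\eta-K\gamma\big)+\chi*\chib,\label{eq:chi}\\
\Db\omega=\Omega^2\big(K+2\eta\cdot\etab-|\etab|^2\big)+\chi*\chib .\label{eq:omega}
\end{gather}
The conjugates of \eqref{eq:eta}--\eqref{eq:omega}, obtained by exchanging underlined and non-underlined quantities, hold as well. The curvature is recovered from
\begin{equation}\label{eq:curv}
\begin{aligned}
\Omega^2\alpha&=-D\chi+\chi*\chi+\omega*\chi, &\qquad \Omega^2\beta&=\Omega\,(d\tr\chi-\dv\chi+\chi*\etab),\\
\Omega^2\rho&=-\Omega^2K+\chi*\chib, & \Omega^2\sigma&=\Omega^2\operatorname{curl}\eta+\chi*\chib,
\end{aligned}
\end{equation}
and from the analogous formulas for $\ab$ and $\bb$.

\subsection{The symmetric hyperbolic system}\label{sec:system}

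At each $(u,v)$, let $e:(T\SSS,\gamma_0)\to(T\SSS,\gamma)$ be an orientation-preserving bundle isometry which is parallel along $L$. This means that
\begin{equation}\label{eq:e}
De=-\chi^\sharp e .
\end{equation}
By \eqref{eq:hyp}, $\chi=O(e^{-p_0s})$ on $\HH$. So we may choose $e$ on $\HH$ with $e-\mathrm{Id}=O(e^{-p_0s})$, and the same bound then holds for all its derivatives. We extend $e$ smoothly to $\Hb$ as an isometry, and then everywhere by \eqref{eq:e}. Note that $\gamma$ is a smooth function of $e$, and that $e_0=\mathrm{Id}$.

Pulling back by $e$ turns the projected spacetime connection on the spheres into $\no+\sA J$. Here $J$ is the generator of rotations, and $\sA$ is a spacetime one-form with $\sA(L)=0$. Let $f=\Omega e$, and let $f_1,f_2$ be the images under $f$ of a local $\gamma_0$-orthonormal frame. Our unknown is the following collection of tensors on $(\SSS,\gamma_0)$:
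\[
\Phi=\Big(h,\ b,\ f,\ \sA(\Lb),\ \sA\circ f;\quad \chi,\ \chib,\ \omega,\ \omb,\ \Omega\eta,\ \Omega\etab;\quad \Omega^2\alpha,\ \Omega^2\beta,\ \Omega^2\rho,\ \Omega^2\sigma,\ \Omega^2\bb,\ \Omega^2\ab\Big).
\]
The second and third groups are pulled back by $e$. The background $\Phi_0$ depends only on $(t,x)$ and is bounded with all its derivatives. The next lemma is a version of a well-known reduction \cite{Fr,RT}.

\begin{lemma}\label{lem:system}
For a vacuum metric \eqref{eq:loggauge},
\begin{equation}\label{eq:system}
\PP(\Phi):=\M^4\pr_s\Phi+\M^3\big(\pr_{\us}+\no_b\big)\Phi+\M^A\no_{f_A}\Phi-Q(\Phi)=0 .
\end{equation}
Here $\M^3$ and $\M^4$ multiply each component by a non-negative constant, and $\M^3+\M^4>0$. The $\M^A$ are symmetric and $\no$-parallel. Apart from one additive term $\omega_0(t)$, the map $Q$ is a polynomial of degree two with parallel coefficients.
\end{lemma}

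\begin{proof}
We use the equations of \cite[Section 2.2]{Luk12}. They express $\nabla_4\chi$, $\nabla_4\eta$, $\nabla_4\omb$, $\nabla_3\chib$, $\nabla_3\etab$ and $\nabla_3\omega$ as sums of curvature components and products of two connection coefficients. The Bianchi equations come in four pairs. Two of them have principal parts
\[
\begin{cases}\nabla_3\alpha-\nabla\widehat\otimes\beta,\\ \nabla_4\beta-\dv\alpha,\end{cases}
\qquad
\begin{cases}\nabla_3\beta-\nabla\rho-{}^*\nabla\sigma,\\ \nabla_4(\rho,\sigma)-(\dv\beta,-\dv{}^*\beta),\end{cases}
\]
and the other two are their conjugates. The remaining terms are products of a connection coefficient and a curvature component. Each pair becomes symmetric once its equations are multiplied by suitable positive constants. Adding the four pairs gives a symmetric system. In it $\alpha$ is differentiated along $e_3$, $\ab$ along $e_4$, and every other component along both.

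Now multiply the structure equations by $\Omega^2$ and the Bianchi equations by $\Omega^3$. The derivatives of $\log\Omega$ along $L$, $\Lb$ and $f_A$ are $\omega$, $\omb$ and $\frac12\Omega(\eta+\etab)_A$. So the rescaled unknowns satisfy equations of the same form, with derivatives along $L$, $\Lb$ and $f_A$. After the pull-back by $e$, these derivatives become
\[
\pr_s,\qquad \pr_{\us}+\no_b+\sA(\Lb)J,\qquad \no_{f_A}+\sA(f_A)J .
\]
The terms containing $\sA$ are quadratic in $\Phi$.

It remains to treat the first group of unknowns. By \eqref{eq:b} and \eqref{eq:e},
\[
\pr_sh=\omega-\omega_0,\qquad \pr_sf=f(\omega-\chi),\qquad \pr_sb=-2f(\Omega\eta-\Omega\etab).
\]
For $Y=\Lb$ or $Y=f_A$ we have $\pr_s(\sA(Y))=d\sA(L,Y)+\sA([L,Y])$. The commutator $[L,Y]$ is given by the previous line, so the last term is quadratic in $\Phi$. The term $d\sA(L,Y)$ is the curvature of the projected connection in the plane $(L,Y)$. By the Gauss equation for a subbundle, it is a multiple of $\Omega^2\sigma$ or of $\Omega^2\,{}^*\beta$, plus products of two entries of the second group.
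\end{proof}

\subsection{The energy inequality}\label{sec:energy}

Lowering $p_0$ if necessary, we fix from now on
\[
0<q<p<p_0<1 .
\]
For $u_0<1$ small and $s_*$ large we work in the region
\[
\RR=\{0\le s\le s_*,\ \ 0<u\le u_0,\ \ t\le s_*+\log u_0-1\},\qquad \Sigma_t=\RR\cap\{t=\text{const}\}.
\]
Each $\Sigma_t$ is the product of $\SSS$ with an $s$-interval of length at least one. Constants are independent of $s_*$ and $u_0$ unless we say otherwise. We let $s_*\to\infty$ at the end.

Let $\pr^j$ stand for the operators $S^i\no^{j-i}$. We denote by $|T|_k$ the $C^k(\Sigma_t)$ norm defined by these derivatives, and we set
\[
\|T\|_k^2=\sum_{j\le k}\int_{\Sigma_t}u^{-2p}\,|\pr^jT|^2\,ds\,dA_{\gamma_0}.
\]
On $s$-intervals of unit length the weight is comparable to a constant. So the usual Moser estimates for products, compositions and commutators hold for these norms, with the low-order factor measured in $|\cdot|_k$. For the same reason we have, for $k\le j\le n$ and $k<n$,
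\begin{equation}\label{eq:sobolev}
|\pr^kT|\lesssim u^p\,\|T\|_{k+2},\qquad \|T\|_j\lesssim\|T\|_k^{1-\vartheta}\,\|T\|_n^{\vartheta},\qquad \vartheta=\frac{j-k}{n-k}.
\end{equation}

Let $\Phi$ solve \eqref{eq:system}, and let $\Phi_*$ be any smooth field of the same type. The difference $R=\Phi-\Phi_*$ satisfies
\begin{equation}\label{eq:difference}
\M^4\pr_sR+\M^3(\pr_{\us}+\no_b)R+\M^A\no_{f_A}R=\mathcal B_*R+Q_2(R)-\PP(\Phi_*).
\end{equation}
Here $Q_2$ is the quadratic part of $Q$, and $\mathcal B_*$ is affine in $\Phi_*$ and $\no\Phi_*$. Define
\[
E^{(j)}(t)=\int_{\Sigma_t}u^{-2p}\big\langle(\M^3+\M^4)\pr^jR,\pr^jR\big\rangle,\qquad
I(t)=\sum_{j\le n}\int_{\Sigma_t\cap\{s=0\}}u^{-2p}|\pr^jR|^2 .
\]

\begin{lemma}\label{lem:energy}
The energy $E=\sum_{j\le n}E^{(j)}\sim\|R\|_n^2$ satisfies
\[
\frac{dE}{dt}\le C\big(E+\|\PP(\Phi_*)\|_n^2+I(t)\big),
\]
where $C$ depends only on $n$ and on bounds for $|R|_1$ and $|\Phi_*|_{n+1}$.
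\end{lemma}

\begin{proof}
Apply $\pr^j$ to \eqref{eq:difference}, pair with $u^{-2p}\pr^jR$, and integrate between two slices. The flux matrices through $\{s=s_*\}$ and $\{u=u_0\}$ are $\M^4$ and $\M^3$. These two boundaries lie to the future, so their contributions have a good sign. The boundary $\{s=0\}$ contributes $I(t)$. The bulk terms come from the weight, from $\no b$ and $\no f$, from the commutators, and from the right-hand side. The Moser estimates bound all of them as stated.
\end{proof}

\subsection{Local existence and continuation}\label{sec:local}

We use the following theorem of Rendall \cite{Re} and Luk \cite{Luk12}. \emph{Smooth characteristic data on two compact null hypersurfaces meeting in a sphere have a smooth vacuum development in a future neighbourhood of the two hypersurfaces. It is unique in double null gauge, and the size of the neighbourhood depends only on finitely many derivatives of the data.} In \cite{Luk12} the lapse equals one on the initial hypersurfaces. Any other choice is reached by solving the eikonal equation in the development.

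Thus the solution exists near $\Hb$ and near every compact part of $\HH$. In particular it exists on $\RR\cap\{t\le T\}$ when $T$ is sufficiently negative.

\begin{lemma}\label{lem:continuation}
Suppose that the solution exists on $\RR\cap\{t<T\}$, and that $|\Phi|_1$ stays bounded as $t\to T$. Then it extends smoothly to $\RR\cap\{t\le T+\epsilon\}$ for some $\epsilon>0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:energy} with $\Phi_*=\Phi_0$ on $[T-1,T)$. The term $I(t)$ is bounded, because the solution is smooth near $\Hb$. So all $\pr^j\Phi$ are bounded, and \eqref{eq:system} then bounds the remaining derivatives. Since $h$ and $e^*\chi$ are bounded and $s\le s_*$, neither $\Omega$ nor $e$ degenerates. Hence the metric is smooth up to $\Sigma_T$. Every point slightly above $\Sigma_T$ lies in a small characteristic rectangle whose two past sides lie in $\{t\le T\}$ or on $\Hb$. The local theorem applies to these rectangles.
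\end{proof}

\section{Estimates in the interior}\label{sec:estimates}

In Section \ref{sec:jets} we estimate the transversal derivatives on the event horizon. We use them in Section \ref{sec:red} to reach $t=0$. Section \ref{sec:blue} treats $t\ge0$, and Section \ref{sec:end} concludes the proof.

\subsection{Transversal derivatives on the event horizon}\label{sec:jets}

Let $\mathcal S$ be the class of smooth tensor fields of $(s,x)$, $s\ge0$, which are $O(e^{-p_0s})$ together with all their derivatives.

\begin{lemma}\label{lem:jets}
The field $\Phi$ is a smooth function of $(z,s,x)$ up to $z=0$. All its Taylor coefficients
\[
\Phi^{(j)}=\frac1{j!}\,\pr_z^j(\Phi-\Phi_0)\big|_{z=0}
\]
belong to $\mathcal S$.
\end{lemma}

\begin{proof}
The functions $(y,s,x)$ are smooth coordinates near $\HH=\{y=0\}$. In them $L=\pr_s+y\pr_y$ and $\Lb=y(\pr_y+b')$, where $b=yb'$. We also write $\chib=y\chib'$ and $\omb-\omb_0=y\omb'$. The primed quantities are smooth, and so are $h$ and $\Omega^2/y=\Gamma e^{2h}(1+y)^{-2}$.

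We divide the unknowns into two groups,
\[
X=(\gamma,h,\etab,\chi,\omega),\qquad X'=(\chib',\omb',b'),
\]
and we eliminate $\eta$ by \eqref{eq:b}. Consider the definitions of $\chib$ and $\omb$, the conjugate of \eqref{eq:eta}, and \eqref{eq:chi}--\eqref{eq:omega}. Dividing them by $y$, we get
\begin{equation}\label{eq:X}
\pr_yX=F(X,X').
\end{equation}
Dividing the first equation of \eqref{eq:b} and the conjugates of \eqref{eq:chi}--\eqref{eq:omega} by $y$, we get
\begin{equation}\label{eq:Xprime}
(\pr_s+y\pr_y+1)X'=F'(X)+\chi*\chib' .
\end{equation}
Here $F$ and $F'$ are smooth functions of $(y,x)$, of their arguments, and of angular derivatives of these. The background solves the same equations, with $\chi_0=\chib'_0=0$.

Let $X_j$ and $X_j'$ be the coefficients of $y^j$ in the Taylor series of the differences between these quantities and their background values. On $\HH$ we have $h=0$, $\omega=\omega_0$, $\etab=\varpi$ and $\chi=\frac12v\pr_v\gamma$. So \eqref{eq:hyp} says that the coefficient of order zero of the first group lies in $\mathcal S$.

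Suppose that the coefficients of the first group lie in $\mathcal S$ up to order $j$, and those of the second group up to order $j-1$. Then \eqref{eq:Xprime} gives
\[
(\pr_s+j+1)X'_j=\chi|_{\HH}*X_j'+(\text{an element of }\mathcal S).
\]
Now $\chi|_\HH$ is integrable in $s$, and $j+1>p_0$. Hence $X'_j=O(e^{-p_0s})$, whatever its value at $s=0$. Differentiating the equation shows that $X'_j\in\mathcal S$. Then \eqref{eq:X} gives $X_{j+1}\in\mathcal S$, which completes the induction.

The same argument applies to the coefficients of $e-\mathrm{Id}$. The one of order zero lies in $\mathcal S$ by our choice of $e$. By \eqref{eq:e}, the one of order $j\ge1$ solves an equation of the above type with $\pr_s+j$, and $j>p_0$.

Finally, $\Omega$ is $z$ times a smooth function of $(y,x,h)$. By \eqref{eq:curv} and the definition of $\sA$, the field $\Phi$ is a smooth function of $(z,x)$ and of finitely many derivatives of $(X,X',e)$ along $\pr_s$, $y\pr_y$ and $\no$. The lemma follows.
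\end{proof}

\subsection{The redshift region}\label{sec:red}

\begin{proposition}\label{prop:red}
Let $n\ge7$. If $u_0$ is small enough, depending on $n$ and on the data, then the solution exists on $\RR\cap\{t\le0\}$, and
\begin{equation}\label{eq:red}
\|\Phi-\Phi_0\|_n\le C_n\qquad\text{on }\Sigma_0 .
\end{equation}
\end{proposition}

\begin{proof}
For an integer $\lambda\ge1$, to be chosen below, set
\[
\Phi_*=\Phi_0+\sum_{j=0}^\lambda z^j\Phi^{(j)},\qquad R=\Phi-\Phi_*,\qquad \ell=\lambda+1-2p .
\]

\emph{The error terms.} In the coordinates $(z,s,x)$, the derivatives in \eqref{eq:system} are $\pr_s+\frac12z\pr_z$, $\frac12z\pr_z$ and $\no$. They preserve the order of vanishing at $z=0$. Since $\PP(\Phi)=0$, it follows that $\PP(\Phi_*)$ vanishes there to order $\lambda+1$. On the other hand $\PP(\Phi_*)=\PP(\Phi_*)-\PP(\Phi_0)$. By Lemma \ref{lem:jets}, all its derivatives are therefore $O(e^{-p_0s})$ for $0\le z\le1$. Taylor's formula gives
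\[
|\pr^j\PP(\Phi_*)|\le C_{j,\lambda}\,z^{\lambda+1}e^{-p_0s}.
\]
Since $u^{-2p}=e^{-2pt}e^{2ps}$ and $p<p_0$, we obtain $\|\PP(\Phi_*)\|_n^2\le C_\lambda e^{\ell t}$.

The solution is smooth near $\Hb$, so $\pr^jR=O(z^{\lambda+1})$ on $\{s=0\}$. Thus $I(t)\le C_\lambda e^{\ell t}$. In the same way $E(t)=O(e^{\ell t})$ as $t\to-\infty$, with a constant that may depend on $s_*$.

\emph{The coefficients.} For $y\le1$ and $v\ge1$ we have $zv^{-p_0}\le u^{\min(1/2,\,p_0)}$. Hence, if $u_0$ is small depending on $\lambda$,
\[
|\Phi_*|_{n+1}\le|\Phi_0+\Phi^{(0)}|_{n+1}+1 .
\]
The right-hand side has a bound independent of $\lambda$.

\emph{The bootstrap.} Assume that $|R|_1\le1$ up to some time $T\le0$. This holds when $T$ is sufficiently negative. Lemma \ref{lem:energy} gives
\[
\frac{dE}{dt}\le C_*E+C_\lambda e^{\ell t},
\]
with $C_*$ independent of $\lambda$. We choose $\lambda$ so that $\ell>C_*$. Then $e^{-C_*t}E(t)\to0$ as $t\to-\infty$, and integration gives $E(t)\le C_\lambda e^{\ell t}$, uniformly in $s_*$. By \eqref{eq:sobolev}, $|R|_1\le C_\lambda u_0^p$, which is at most $\frac12$ for small $u_0$. Lemma \ref{lem:continuation} now shows that the solution exists up to $t=0$.

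On $\Sigma_0$ we have $u^{-p}=e^{ps}$, so $\|\Phi_*-\Phi_0\|_n\le C_\lambda$ by Lemma \ref{lem:jets}. Together with the bound on $E(0)$, this proves \eqref{eq:red}.
\end{proof}

\subsection{The blueshift region}\label{sec:blue}

For $t\ge0$ the slices $\Sigma_t$ do not meet $\{s=0\}$. We use the coordinates $(t,\us,x)$, in which
\[
D=\pr_t,\qquad \Db=\pr_t-S+\LL_b,\qquad \pr_tu=0,\qquad Su=-u .
\]
Besides $\Psi=\Phi-\Phi_0$, we consider the smaller set of unknowns $\Theta=(\mm,P,\Pb)$, where
\[
\mm=(e-\mathrm{Id},\ h,\ \eta-\eta_0,\ b-b_0),\qquad P=(\chi,\ \omega-\omega_0),\qquad \Pb=(\chib,\ \omb-\omb_0).
\]
These are neither rescaled by $\Omega$ nor pulled back by $e$.

We subtract the background from \eqref{eq:b}--\eqref{eq:omega}, from their conjugates, and from \eqref{eq:e}. Since $\Omega_0^2=e^{-t}\,\Gamma(1+e^{-t})^{-2}$, and since $\omega_0$ does not depend on $x$, we obtain
\begin{align}
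\pr_t\mm&=G_1\cdot(P,\no P)+e^{-t}G_2,\label{eq:m}\\
(\pr_t-S+\LL_b)P&=e^{-t}G_3+\chi*\chib,\label{eq:P}\\
\pr_t\Pb&=e^{-t}G_4+\chi*\chib .\label{eq:Pb}
\end{align}
Here $G_1,G_2$ are smooth functions of $(\mm,\no\mm)$, and $G_3,G_4$ are smooth functions of $(\mm,\no\mm,\no^2\mm)$. They also depend on $(t,x)$, with derivatives bounded uniformly for $t\ge0$. The functions $G_2,G_3,G_4$ vanish when their arguments do.

For a small $\delta>0$ we make the bootstrap assumption
\begin{equation}\label{eq:boot}
|\mm|_3+|\Pb|_3+e^{qt}|P|_3\le\delta\qquad\text{for }0\le t\le T .
\end{equation}

\begin{lemma}\label{lem:compare}
Under \eqref{eq:boot} we have $|\Psi|_1\le C\delta$ and $\|\Theta\|_n\le C_n\,e^{t/2}\|\Psi\|_n$.
\end{lemma}

\begin{proof}
The one-form $\sA$ is determined by $e$, $b$, $\chib$ and the first derivatives of $e$ and $b$. The curvature is given by \eqref{eq:curv}. The $t$-derivatives occurring in these expressions, such as $D\chi$ and $\Db\chib$, can be eliminated by \eqref{eq:m}--\eqref{eq:Pb}. No negative power of $\Omega$ appears. So $\Psi$ is a smooth function of $\pr^j\Theta$, $j\le2$, uniformly in $t\ge0$, and it vanishes when these do. This proves the first bound.

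Conversely, $e=e^{-h}f/\Omega_0$ and $\eta=e^{-h}(\Omega\eta)/\Omega_0$. Thus $\Theta$ is a smooth function, vanishing at the origin, of $\Psi$ and of the quotients by $\Omega_0$ of the $f$- and $\Omega\eta$-components of $\Psi$. By \eqref{eq:boot} all these arguments are $O(\delta)$. Since $\Omega_0^{-1}\sim e^{t/2}$, the Moser estimate gives the second bound.
\end{proof}

The point of the next lemma is that $C_0$ does not depend on $n$.

\begin{lemma}\label{lem:top}
There is a constant $C_0$ with the following property. For every $n$, if \eqref{eq:boot} holds with $\delta$ small depending on $n$, then
\[
\|\Psi(t)\|_n\le C_n\,e^{C_0t}\,\|\Psi(0)\|_n\qquad\text{for }0\le t\le T.
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:difference} with $\Phi_*=\Phi_0$ and $R=\Psi$. By \eqref{eq:background}, $\no_{b_0}$ equals $-\frac{2y}{1+y}\LL_Z$ up to a bounded operator of order zero. So the equation reads
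\begin{equation}\label{eq:top}
\M^4\pr_t\Psi+\M^3\Big(\pr_t-S-\frac{2y}{1+y}\LL_Z\Big)\Psi+\Big[\M^3\no_{b-b_0}+\M^A\no_{f_A}\Big]\Psi=\mathcal B\Psi+Q_2(\Psi).
\end{equation}
The coefficient $\mathcal B(t,x)$ depends only on $g_0$ and is bounded with all its derivatives. We estimate $E^{(j)}$ as in Lemma \ref{lem:energy}, keeping track of the constants.

Since $Z$ is Killing for $\gamma_0$, the operator $\LL_Z$ commutes with $\pr^j$ and is skew-adjoint. So the first two terms of \eqref{eq:top} produce no commutator. The derivative of the weight and the term $\mathcal B\,\pr^j\Psi$ contribute at most $C'E^{(j)}$, with $C'$ an absolute constant. The commutator $[\pr^j,\mathcal B]\Psi$ has order $j-1$.

The coefficients in the square bracket are sums of components of $\Psi$ and of $f_0$, and $f_0$ is $O(e^{-t/2})$ with all its derivatives. We apply the Moser estimates to the bracket and to $Q_2$, using $|\Psi|_1\le C\delta$. For $j\le n$ this gives
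\[
\frac{d}{dt}E^{(j)}\le C'E^{(j)}+C_n\big(\delta+e^{-t/2}\big)\|\Psi\|_j^2+C_n\|\Psi\|_{j-1}\|\Psi\|_j ,
\]
where the last term is absent for $j=0$.

For $0<\mu<1$ let $E_\mu=\sum_{j\le n}\mu^jE^{(j)}$. Then $\mu^j\|\Psi\|_j^2\lesssim E_\mu$, and so
\[
\frac{d}{dt}E_\mu\le\Big(C'+C_n\big(\delta+\mu^{1/2}+e^{-t/2}\big)\Big)E_\mu .
\]
Choose $\mu$ and $\delta$ with $C_n(\delta+\mu^{1/2})\le1$. Since $e^{-t/2}$ is integrable, the lemma follows with $2C_0=C'+1$.
\end{proof}

We now fix $n\ge7$ so large that
\begin{equation}\label{eq:nu}
\nu:=\frac{2\,(C_0+2)}{n-5}\le\frac12\min(q,1-q).
\end{equation}

\begin{proposition}\label{prop:blue}
If $u_0$ is small enough, then the solution exists on all of $\RR$, and for $t\ge0$
\begin{equation}\label{eq:blue}
\|\mm\|_6+\|\Pb\|_5+e^{qt}\|P\|_5\le C .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:red} and \eqref{eq:sobolev}, we have $|\Psi|_3\le Cu_0^p$ on $\Sigma_0$. There $\Omega_0\sim1$, so $\Theta$ is a smooth function of $\Psi$. Hence $\|\Theta(0)\|_n\le C$, and \eqref{eq:boot} holds at $t=0$ with $\delta/2$ in place of $\delta$ when $u_0$ is small.

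Assume \eqref{eq:boot} on $[0,T]$. Lemmas \ref{lem:compare} and \ref{lem:top}, together with \eqref{eq:red}, give
\[
\|\Theta(t)\|_n\le C\,e^{(C_0+1)t}.
\]
Let $\Lambda(t)$ be one plus the supremum over $[0,t]$ of the left-hand side of \eqref{eq:blue}. We interpolate between the orders $5$ and $n$, for which $\vartheta=2/(n-5)$ in \eqref{eq:sobolev}. By \eqref{eq:nu},
\begin{equation}\label{eq:interp}
\|\mm\|_7\le C\Lambda\,e^{\nu t},\qquad \|P\|_7\le C\Lambda\,e^{(\nu-q)t}.
\end{equation}
The Moser estimates and \eqref{eq:boot} also give
\begin{equation}\label{eq:product}
\|\chi*\chib\|_5\le C\delta\|P\|_5+C\delta e^{-qt}\big(\|\Pb\|_5+\|\mm\|_5\big)\le C\delta\Lambda\,e^{-qt}.
\end{equation}

We now estimate the transport equations \eqref{eq:m}--\eqref{eq:Pb}. As in Lemma \ref{lem:energy}, the boundary terms have a good sign. The weight is constant along $\pr_t$. So \eqref{eq:m} and \eqref{eq:Pb}, with \eqref{eq:interp} and \eqref{eq:product}, give
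\begin{align}
\frac{d}{dt}\|\mm\|_6&\le C\|P\|_7+C\big(|P|_1+e^{-t}\big)\|\mm\|_7\le C\Lambda\,e^{(\nu-q)t},\label{eq:m-est}\\
\frac{d}{dt}\|\Pb\|_5&\le Ce^{-t}\|\mm\|_7+C\delta\Lambda e^{-qt}\le C\Lambda\,e^{(\nu-q)t}.\label{eq:Pb-est}
\end{align}

For \eqref{eq:P}, the identity $(\pr_t-S)u^{-p}=-p\,u^{-p}$ produces a damping term. The operator $\LL_{b_0}$ commutes with $\pr^j$ and is skew-adjoint. The operator $\LL_{b-b_0}$, its commutators included, contributes at most
\[
C|\mm|_1\|P\|_5+C|P|_1\|\mm\|_6\le C\delta\Lambda e^{-qt}.
\]
Therefore
\[
\frac{d}{dt}\|P\|_5\le-p\|P\|_5+C\Lambda\,e^{(\nu-1)t}+C\delta\Lambda\,e^{-qt}.
\]
Since $q<p$, integrating gives
\begin{equation}\label{eq:P-est}
e^{qt}\|P(t)\|_5\le\|P(0)\|_5+C\int_0^te^{(q+\nu-1)t'}\Lambda(t')\,dt'+\frac{C\delta}{p-q}\,\Lambda(t).
\end{equation}

We fix $\delta$ so small that Lemma \ref{lem:top} applies and that the last term of \eqref{eq:P-est} is at most $\frac12\Lambda(t)$. By \eqref{eq:nu}, both $q-\nu$ and $1-q-\nu$ are at least $\nu$. Combining \eqref{eq:m-est}, \eqref{eq:Pb-est} and \eqref{eq:P-est}, we find
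\[
\Lambda(t)\le C+C\int_0^te^{-\nu t'}\Lambda(t')\,dt' .
\]
Gr\"onwall's inequality gives $\Lambda\le C$, which is \eqref{eq:blue} on $[0,T]$.

By \eqref{eq:sobolev}, the left-hand side of \eqref{eq:boot} is then at most $Cu_0^p$. For small $u_0$ this is at most $\delta/2$, so the bootstrap assumption is improved. Lemmas \ref{lem:compare} and \ref{lem:continuation} now show that the solution exists, and satisfies \eqref{eq:blue}, on all of $\RR\cap\{t\ge0\}$.
\end{proof}

The parameters were chosen in the order $n$, $\delta$, $\lambda$, $u_0$. None of them depends on $s_*$.

\subsection{The extension across the Cauchy horizon}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By uniqueness, the solutions obtained for different $s_*$ agree. Letting $s_*\to\infty$ proves the first statement. By \eqref{eq:blue}, \eqref{eq:sobolev} and \eqref{eq:m}, for $uv\ge1$ we have
\begin{equation}\label{eq:final}
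|\mm|+|\pr\mm|\le Cu^p,\qquad |\pr_t\mm|\le Cu^p(uv)^{-q}.
\end{equation}

With $V=-1/v$, equations \eqref{eq:loggauge} and \eqref{eq:background} give
\[
g=-\frac{4\Gamma e^{2h}}{(u-V)^2}\,du\,dV+\gamma_{AB}(dx^A-B^Adu)(dx^B-B^Bdu),\qquad B=-\frac{2Z}{u-V}+\frac{b-b_0}{u}.
\]
So for $u>0$ the components of $g$ are smooth functions of $(u,V,x)$ and of $\mm$, up to $V=0$. In the coordinates $(u,V,x)$ we have
\[
\pr_V=v\,\pr_t,\qquad \pr_u=u^{-1}(\pr_t-S).
\]
By \eqref{eq:final}, when $u$ ranges in a compact subset of $(0,u_0]$, the $u$- and $x$-derivatives of $g$ are bounded and $\pr_Vg=O(|V|^{q-1})$. Hence $g$ extends to $\{V=0\}$ with H\"older exponent $q$. The extension is non-degenerate, since $|\mm|\le\delta$. The hypersurface $\{V=0\}$ is null by the form of $g$, and the bound on the Christoffel symbols follows. This proves the second statement. The third is contained in \eqref{eq:final}, since $\gamma$ is a smooth function of $e$ and $q<p$.
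\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $V>0$ and $0<u<u_0$, let the components of $g$ be equal to their values at $V=0$. This is a continuous Lorentzian metric. Its Christoffel symbols are locally bounded for $V\ge0$, and they are $O(|V|^{q-1})$ for $V<0$. If $p_0>\frac12$ we may take $q>\frac12$, and then they belong to $L^2_{\rm loc}$.
\end{proof}

\appendix

\section{Admissible data and the horizon instability}\label{sec:data}

We show here that \eqref{eq:hyp} leaves the radiation on the horizon free. Let $\hat\gamma(v)$ be any family of metrics which has the area form of $\gamma_0$ and satisfies the bound imposed on $\gamma$ in \eqref{eq:hyp}. For $\gamma=\psi^2\hat\gamma$ and $k=\frac12\pr_v\gamma$, the constraint equations on $\HH$ are
\[
\pr_v^2\psi=-\tfrac18|\pr_v\hat\gamma|^2_{\hat\gamma}\,\psi,\qquad \pr_v(\varpi\,dA_\gamma)=(d\tr k-\dv k)\,dA_\gamma .
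\]
The coefficient in the first equation is $O(v^{-2-2p_0})$. So it has a solution with $\psi-1=O(v^{-2p_0})$, and this solution is positive for large $v$. The right-hand side of the second equation is then $O(v^{-1-p_0})$. So it has a solution with $\varpi-\varpi_0=O(v^{-p_0})$. The derivatives obey the same bounds.

We restrict to large $v$ and rescale $v$ so that it starts at $1$. This gives data on $\HH$ satisfying \eqref{eq:hyp}. On $\Hb$, the conformal class of the sections and the initial expansion can be chosen arbitrarily.

The curvature of these solutions need not stay bounded along $\HH$. Take $\gamma=\gamma_0$ and $\varpi=\varpi_0$ on $\HH$, so that \eqref{eq:hyp} holds for every $p_0$. We use the null pair associated with $\pr_v$ and $\pr_u+B$, which is regular on $\HH$. Along $\HH$ the quantities $\gamma$, $N$, $\eta$, $\etab$ are those of $g_0$, and the second fundamental form of $\HH$ vanishes. By the conjugate of \eqref{eq:chi}, the ingoing second fundamental form is independent of $v$, and so it equals its arbitrary value on $\HH\cap\Hb$. By the Gauss and Codazzi equations, $\rho$, $\sigma$ and $\bb$ are independent of $v$ as well.

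The Bianchi equation for $\nabla_4\ab$ now shows that $\pr_v\ab$ is independent of $v$. It is given by a second order operator applied to the ingoing second fundamental form. On the trace-free part, the principal part of this operator is a non-zero multiple of $\nabla\widehat\otimes\dv$. Hence $\pr_v\ab\neq0$ for suitable data on $\Hb$, and then $\ab$ grows linearly along the event horizon. By Corollary \ref{cor:main}, these solutions nevertheless have a Cauchy horizon, across which the metric extends continuously with locally square integrable Christoffel symbols.

\end{document}
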